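# Self-Indexing in LZ77 Space with Near-Optimal Search Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Collections of genomes, source code and document versions are so repetitive that the number $z$ of phrases in their LZ77 parsing is far below their length $n$. A self-index should search such a text without giving up this compression. The LZ77 self-index of Kreft and Navarro has size proportional to $z$, but its search time for a pattern of length $m$ includes a term $m^2H$, where the height $H$ of the parsing can be polynomial in $n$. The faster indexes found since then can be larger by a logarithmic factor.

We present a self-index of $O(z)$ words that locates the $occ$ occurrences of a pattern in worst-case time $O(m+(occ+1)\log^\epsilon n)$, for any constant $\epsilon>0$. With $O(z\log^\epsilon n)$ words the time becomes the optimal $O(m+occ)$. Both results hold with $z$ replaced by the size of any bidirectional macro scheme. We also show that a cost of $\log^{o(1)}n$ per occurrence in $O(z)$ words would improve the best known bound for linear-space orthogonal range reporting.

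## 1 Introduction

Many large text collections consist of near-copies of a few documents. The LZ77 parsing [ZL77] captures this redundancy by cutting the text into $z$ phrases, each described by a pointer to an earlier occurrence. To work on the compressed collection we need a *self-index*, a structure that replaces the text, finds patterns in it and reproduces any part of it.

Kreft's thesis [Kre10] gave the first self-index based on LZ77. It takes $O(z)$ words plus $o(n)$ bits, and locates a pattern in time $O(m^2H+m\log z+occ\cdot D\log z)$. Here $H$ is the length of the longest chain of copies and $D$ is the nesting depth of the sources. The factor $H$ is the cost of reading one symbol. The factor $m^2$ comes from splitting the pattern in every possible way and checking each split against the text. The thesis asks whether $m^2$ can be reduced to $m$.

Later work removed both factors by moving to larger representations, such as grammars. To our knowledge, no index of $O(z)$ words was known even with time $(m\log n)^{O(1)}$ per occurrence. We obtain the search time of those larger indexes within $O(z)$ words. Our result applies to every *macro scheme*, a parsing whose pointers may go in either direction.

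**Theorem 1.1.** *Let $T$ be a text of length $n$ with a macro scheme of $b$ phrases and height $H$, and let $\epsilon>0$ be a constant.*

1. *There is an index of $O(b)$ words that locates the $occ$ occurrences of any pattern of length $m$ in time*
$$O(m+(occ+1)\log^\epsilon n),$$
*and extracts any substring of length $\ell$ in time $O(\ell+\min\{H\log\log n,\ n^\epsilon\})$.*
2. *With $O(b\log^\epsilon n)$ words, the locating time is $O(m+occ)$.*

*The times are worst-case and the answers are always correct. In particular, the bounds hold with $z$ in place of $b$.*

### 1.1 Contributions

**Section 3.** Every macro scheme can be read in constant time per symbol, within $O(b)$ words, from any $O(b)$ positions chosen in advance. This removes the factor $H$ from the search. The thesis obtained constant time per symbol only for its restricted parsing LZ-End, from phrase ends.

**Section 4.** A label of $O(\log n)$ bits per chosen position lets us check many splits of a pattern together. This removes the factor $m^2$ without random access to the text.

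**Section 5.** We build the index from these two tools, and show that its cost per occurrence is tied to that of range reporting.

### 1.2 Outline

Section 2 gives definitions, the results we cite, and earlier work. Sections 3 to 5 prove Theorem 1.1. Section 6 states what remains open.

## 2 Basic Concepts

Logarithms are in base 2. We use a RAM with words of $\Theta(\log n)$ bits, and symbols are integers bounded by $n^{O(1)}$. We fix $\epsilon\in(0,1]$, let hidden constants depend on it, and assume that $n$ exceeds a suitable constant.

### 2.1 Strings

**Definition 2.1.** We write $S(i,j]$ for $S[i+1]\cdots S[j]$. A *cut* of $S$ is an integer in $[0,|S|]$, and cut $i$ lies just after position $i$. A pattern $P$ of length $m$ *occurs at* $p$ if $T(p,p+m]=P$.

**Definition 2.2.** An integer $q\ge1$ is a *period* of $S$ if $S[i]=S[i+q]$ whenever both are defined. A *run* is a fragment $S(s,e]$ with smallest period $q$ and length at least $2q$ that cannot be extended on either side with period $q$. Its *root cuts* are the cuts in $[s,e]$ congruent modulo $q$ to the start of its lexicographically least substring of length $q$.

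A string with periods $q,q'$ and length at least $q+q'$ has period $\gcd(q,q')$ [FW65]. Hence, if a string has smallest period $q<\tau$, each of its fragments of length $2\tau$ has smallest period $q$. Such a fragment extends to a unique run of period $q$, which we call *its run*.

### 2.2 Lempel-Ziv Parsings and Macro Schemes

**Definition 2.3** ([SS82]). A *macro scheme* partitions $T$ into $b$ phrases. A phrase is either a *literal*, which is one explicit symbol, or a *copy* of another occurrence of the same string, called its *source*. The *parent* of a position in a copy is the corresponding position in the source. The parent relation must be a forest, the *copy forest*, whose roots are the literals. The *height* $H$ is the largest number of nodes on a root-to-leaf path.

An LZ77 or LZ-End parsing with $z$ phrases is a macro scheme with $b\le2z$, once its trailing symbols are made literals. A scheme for $T$ also gives one for the reverse of $T$, so every structure below has a mirrored version.

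### 2.3 Data Structures

We use the following known results.

**Move structures** [NT21]. Let $\pi$ be a permutation of $[1,N]$ that is a translation on each interval of a partition into $k$ intervals. The partition can be refined into $O(k)$ intervals and stored in $O(k)$ words so that, given $x$ and the index of its interval, we obtain $\pi(x)$ and the index of its interval in constant time.

**Fingerprints** [KR87]. Extend $T$ periodically in both directions, so that $T(i,j]$ is defined for all integers $i\le j$. Unless stated otherwise, substrings and occurrences still refer to $T[1,n]$. We fix a Karp-Rabin function with values of $O(\log n)$ bits and no collisions among equal-length strings $T(i,j]$ of length at most $24n$. A random function has this property with high probability. After $O(m)$ preprocessing, the fingerprint of any substring of $P$ takes constant time. *If $P$ occurs in $T$*, all our fingerprint comparisons are exact.

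In that case, given a fragment of $P$ of length $2\tau$, we can test whether it has a period below $\tau$, and find its run and root cuts, in time $O(\tau+\log m)$. The period and its least rotation take linear time, and the ends of the run are found by binary search.

**Weak prefix search** [BBPV10, GGK+14]. A sorted list of $N$ substrings of $T$ can be indexed in $O(N)$ words as follows. After $O(m)$ preprocessing of $P$, a query with a substring $Q$ of $P$ returns a range of the list in time $O(\log(m+1))$. If some listed string starts with $Q$, the range consists of exactly those strings. Otherwise it is arbitrary.

**Range search.** Given $N$ points on an $N\times N$ grid, the $k$ points in a rectangle can be reported in time $O((k+1)\log^\epsilon N)$ using $O(N)$ words [CLP11]. They can be reported in time $O(\log\log N+k)$ using $O(N\log^\epsilon N)$ words [ABR00]. Interrupting a query tests emptiness within the bound for $k=0$.

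**Predecessor search.** In linear space, predecessors among integers in $[0,2n]$ take time $O(\log\log n)$ [Wil83]. They take constant time if the set has size $\log^{O(1)}n$ [FW93].

### 2.4 Self-Indexes

Most indexes on parsings follow Kärkkäinen and Ukkonen [KU96]. They find some *primary* occurrences by splitting the pattern and querying a grid, and derive the remaining, *secondary*, ones from them. In the table below, $g_{rl}$ is the size of a run-length grammar, $\sigma$ is the alphabet size, and $\delta=\max_k d_k/k$, where $d_k$ is the number of distinct substrings of length $k$.

| Index | Words | Locating time |
|---|---|---|
| [Kre10] | $O(z)$, plus $o(n)$ bits | $O(m^2H+m\log z+occ\cdot D\log z)$ |
| [KN13] | $O(z)$, plus $o(n)$ bits | $O(m^2H+(m+occ)\log z)$ |
| [GGK+14] | $O(z\log(n/z))$ | $O(m\log m+occ\log\log n)$ |
| [CEK+21] | $O(g_{rl})$ | $O(m\log n+occ\log^\epsilon n)$ |
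| [KNO24] | $O(\delta\log\frac{n\log\sigma}{\delta\log n})$ | $O(m+(occ+1)\log^\epsilon n)$ |
| [KNO24] | $O(\delta\log\frac{n\log\sigma}{\delta\log n}\log^\epsilon n)$ | $O(m+occ)$ |
| Theorem 1.1 | $O(b)$ | $O(m+(occ+1)\log^\epsilon n)$ |
| Theorem 1.1 | $O(b\log^\epsilon n)$ | $O(m+occ)$ |

Kosolobov [Kos26] builds an index with nearly the first bounds of [KNO24] in compressed space. Indexes of $O(r)$ words, where $r$ is the number of runs in the Burrows-Wheeler transform, report each occurrence in constant time [NT21], but $r$ can exceed $z$ by a logarithmic factor.

The smallest $b$ is $O(z)$, $O(g_{rl})$, $O(r)$ and $O(\delta\log\frac{n\log\sigma}{\delta\log n})$ [NOP21, KNO24]. It can be a logarithmic factor below the last bound, as on Fibonacci words.

For LZ-End, polylogarithmic access in linear space is known [KS22, BG26]. Changing the parsing does not give $O(z)$ space, however. LZ77 is logarithmically separated from LZ-End and from grammars [BGJ+26], and forcing polylogarithmic height can multiply the number of phrases by $\Omega(\log n/\log\log n)$ [SF26].

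## 3 Text Extraction

### 3.1 Bookmarks

A compressed suffix array reads its text through a permutation $\Psi$ that maps the lexicographic rank of each position to the rank of the next one. We replace the lexicographic order by the depth-first order of the copy forest, and show that $\Psi$ then consists of only $O(b)$ translations.

**Definition 3.1.** Order the roots of the copy forest by position. Order the children of each node by the phrases that contain them, noting that a phrase contains at most one child of a given node. The *tour* is the sequence of $2n$ *events* of a depth-first traversal: $p^\downarrow$ on entering position $p$, and $p^\uparrow$ on leaving it.

Let $\phi(e)$ be the event after $e$ in the tour, cyclically. Let $e^+$ be the event of the same kind at the next text position, where position $n$ is followed by $1$. An event $e$ is *regular* if it is not the exit from a root, neither $e$ nor $\phi(e)$ is at position $n$, and
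$$\phi(e^+)=\phi(e)^+.$$

**Lemma 3.2.** *At most $5b+1$ events are irregular.*

*Proof.* Let $F(q)$ be the set of copies whose source contains position $q$. Let $d_i$ be the displacement from the source of copy $i$ to the copy. The children of $q$ are the positions $q+d_i$ with $i\in F(q)$. Since sources are intervals,
$$\sum_{q<n}|F(q)\,\triangle\,F(q+1)|\le 2b.\tag{1}$$

Consider $p^\downarrow$ with $p<n$ and $F(p)=F(p+1)$. If this set is empty, then $p^\downarrow$ and $(p+1)^\downarrow$ are followed by $p^\uparrow$ and $(p+1)^\uparrow$. Otherwise they are followed by $(p+d_i)^\downarrow$ and $(p+1+d_i)^\downarrow$, where $i=\min F(p)$. In both cases $p^\downarrow$ is regular. By (1), at most $2b+1$ entering events are irregular.

Now consider $p^\uparrow$. Except for the $b$ positions that end a phrase, $p$ and $p+1$ lie in the same copy $i$. Put $q=p-d_i$, so that $i\in F(q)\cap F(q+1)$. There are three cases.

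- If $i$ is the largest element of $F(q)\cup F(q+1)$, then $p^\uparrow$ and $(p+1)^\uparrow$ are followed by $q^\uparrow$ and $(q+1)^\uparrow$.
- If the successor $j$ of $i$ in the union belongs to both sets, they are followed by $(q+d_j)^\downarrow$ and $(q+1+d_j)^\downarrow$.
- Otherwise, $j\in F(q)\,\triangle\,F(q+1)$.

In the first two cases $p^\uparrow$ is regular. In the third, the pair $(q,j)$ determines $i$ and hence $p$, so by (1) this case arises at most $2b$ times. ∎

**Theorem 3.3.** *Given a macro scheme of $b$ phrases, there is a structure of $O(b)$ words under which every position $p$ has a* bookmark *of $O(1)$ words. From it we obtain, in constant time, the literal at the root of $p$ (and so $T[p]$) and the bookmark of $p+1$.*

*Proof.* Let $\operatorname{rank}(e)\in[1,2n]$ be the index of $e$ in the tour, and define the permutation
$$\Psi(\operatorname{rank}(e))=\operatorname{rank}(e^+).$$
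If $e$ is regular and has rank $x$, and $e^+$ is not the last event of the tour, then
$$\Psi(x+1)=\operatorname{rank}(\phi(e)^+)=\operatorname{rank}(\phi(e^+))=\Psi(x)+1.$$
Break $[1,2n]$ after the rank of every event that fails these conditions. By Lemma 3.2 we get $O(b)$ intervals, and $\Psi$ is a translation on each. Each interval lies within one tree, because exits from roots are irregular.

Build a move structure for $\Psi$, and store with each of its intervals the root of that tree. The bookmark of $p$ is $\operatorname{rank}(p^\downarrow)$ together with the index of its interval. ∎

**Example 3.4.** Let $T=\mathtt{a}\,|\,\mathtt{b}\,|\,\mathtt{ababa}$, where the parent of $p\ge3$ is $p-2$. The tour is
$$1^\downarrow3^\downarrow5^\downarrow7^\downarrow7^\uparrow5^\uparrow3^\uparrow1^\uparrow\ \ 2^\downarrow4^\downarrow6^\downarrow6^\uparrow4^\uparrow2^\uparrow,$$
and $\Psi=(9,10,11\mid1\mid8\mid12,13,14\mid2,3,4,5,6,7)$. Ranks 1 to 8 stand for $\mathtt a$ and the others for $\mathtt b$. The orbit $1,9,2,10,3,11,4$ spells $T$.

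With the mirrored structure, $O(1)$ words per cut let us read from that cut in either direction, in constant time per symbol.

### 3.2 Anchors

We need cuts that are chosen consistently in equal contexts. The following is a variant of partitioning and synchronizing sets [BGP20, KK19]. It uses deterministic coin tossing [CV86] stopped after two rounds, as in [Kos26]. We prove the exact form that we need.

**Lemma 3.5.** *There are an integer $K$ with $10\le K=O(\log\log n)$ and sets $A_\tau\subseteq\mathbb Z$, one for each power of two $\tau\le n$, with the properties below. Call $x$ a* $\tau$-anchor *of a substring $S=T(p,p+|S|]$ if $10\tau\le x\le|S|-10\tau$ and $p+x\in A_\tau$.*

- *(a) Whether $x\in A_\tau$ depends only on the string $T(x-10\tau,x+10\tau]$. Thus the anchors of $S$ are the same in all its occurrences.*
- *(b) Distinct elements of $A_\tau$ differ by at least $\tau$.*
- *(c) If $|S|>2K\tau$ and $S$ has no $\tau$-anchor, then $S(K\tau,|S|-K\tau]$ has a period below $\tau$.*
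- *(d) If $P$ occurs in $T$, its anchors for all $\tau$ can be listed in total time $O(m)$.*

*Proof.* Let $A_1=\mathbb Z$. We construct $A_{2\tau}$ from $A_\tau$.

Two elements of $A_\tau$ are *neighbors* if they differ by less than $2\tau$. By (b), neighbors are consecutive. The *context* of $x$ is $T(x-12\tau,x+12\tau]$. An element is *dead* if it has a right neighbor with the same context, and *live* otherwise. Color each live element with the fingerprint of its context. Live neighbors then have different colors.

Twice, replace all colors simultaneously as follows. Let $j$ be the lowest bit where the color differs from that of the live right neighbor, or $j=0$ if there is no such neighbor. The new color is $2j$ plus bit $j$ of the old one. Live neighbors keep different colors, and the final colors are below some $J=O(\log\log n)$. Let $A_{2\tau}$ consist of the live elements whose color is smaller than those of all their live neighbors.

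Two neighbors are never both kept, which gives (b). The decision on $x$ involves only the elements within distance $8\tau$ and their contexts. It therefore depends only on $T(x-20\tau,x+20\tau]$, which gives (a). On $P$ this step takes time $O(1+m/\tau)$, and summing over $\tau\le m$ gives (d).

For (c) we prove the following by induction: if $[u,v]$ misses $A_\tau$ and $v-u>4J\tau$, then $T(u+2J\tau,v-2J\tau]$ has a period below $\tau$. This gives (c) with $K=2J+10$. The claim is vacuous for $\tau=1$.

Suppose that $[u,v]$ misses $A_{2\tau}$ and $v-u>8J\tau$. From a live element, moving to live neighbors of smaller color leads to $A_{2\tau}$ in fewer than $J$ steps. Hence $[u',v']=[u+2J\tau,v-2J\tau]$ contains no live element. If it contains no element of $A_\tau$, the inductive hypothesis applies.

Otherwise, let $x_1<\dots<x_s$ be its elements, and let $x_{s+1}>v'$ be the right neighbor of $x_s$. All of them have the same context. By (a), a context determines $A_\tau$ within distance $2\tau$ of its center. So all the gaps $x_{i+1}-x_i$ equal one value $d<2\tau$, and $x_1-d\in A_\tau$. The latter forces $x_1-d<u'$. The contexts of $x_1,\dots,x_s$ thus cover $T(u',v']$, and each is repeated $d$ positions later. Hence $T(u',v']$ has period $d$. ∎

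### 3.3 Blocks

**Lemma 3.6.** *For each power of two $\tau\le n$, the text can be partitioned into* blocks *of length at most $3K\tau$, all but the first and last of length at least $\tau$, so that the sequence of blocks has a macro scheme of $O(b)$ phrases.*

*Proof.* Cut $T$ into segments at the elements of $A_\tau$. Call a segment $T(x,y]$ *inner* if $T(x-10\tau,y+10\tau]$ lies inside one copy. By Lemma 3.5(a), the inner segments of a copy correspond to consecutive segments of its source, so they form one copy in the sequence of segments.

Make all other segments literals. Each is within distance $10\tau$ of a phrase boundary or an end of $T$, so by Lemma 3.5(b) there are $O(b)$ of them. There are no cycles, because the parent of a segment starts at the parent of its first position.

Now let $S$ be a segment longer than $3K\tau$. By Lemma 3.5(c), its middle part $S(K\tau,|S|-K\tau]$ has smallest period $q<\tau$. Let $q'$ be the least multiple of $q$ that is at least $\tau$. Divide $S$ into its first $K\tau$ symbols, as many blocks of length $q'$ as fit in the middle part, and the remainder.

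This division depends only on the string $S$, so copies remain copies. The blocks of length $q'$ are equal, so a divided literal becomes three literals and one self-overlapping copy. ∎

We apply Theorem 3.3 to the sequence of blocks. Each literal block stores its length, its fingerprint, its position in $T$, and bookmarks to read it from both ends. We can then scan blocks in constant time each, and read any of them through its root.

**Lemma 3.7.** *Fix $\tau$, and suppose that $P$ occurs in $T$. Using $O(b)$ words, plus $O(1)$ words for each cut $c$ of interest, we can compare a substring $T(c,c+\ell]$ lexicographically with a substring of $P$ of the same length in time $O(\ell/\tau+K\tau)$.*

*Proof.* Store the bookmark of position $c+1$, the distance from $c$ to the next block boundary, and the bookmark of the block that starts there. Compare symbols up to that boundary, and then compare whole blocks by fingerprint. On reaching a block that differs or does not fit, compare its symbols. ∎

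### 3.4 Extraction Algorithm

**Lemma 3.8.** *Within $O(b)$ words, any substring of length $\ell$ can be extracted in time $O(\ell+\min\{H\log\log n,n^\epsilon\})$.*

*Proof.* For the first bound, while the requested range lies inside a copy, move it to the source. Each move takes a predecessor search. After fewer than $H$ moves, the range contains the last position of a phrase. We read it in both directions from bookmarks stored there.

For the second bound, let $\mu=\Theta(n^{\epsilon/2})$ be a power of two. Level $0$ has single symbols as blocks. Level $h\ge1$ has the blocks for $\tau=\mu^h\le n$. A last level has $T$ as its only block. There are $O(1)$ levels. Each literal block stores the bookmark and position of the block one level below that contains its first symbol.

Suppose that the range lies in a literal block, as it does initially. Scan the $O(K\mu)$ blocks of the level below that overlap this block. If the range lies inside one of them, move it to the root of that block and descend. Otherwise it consists of a block suffix, some whole blocks and a block prefix, and we read these from their roots. The total time is $O(\ell+K\mu)=O(\ell+n^\epsilon)$. ∎

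## 4 Verifying Candidates

A *candidate* is a pair $(i,c)$ of a cut of $P$ and a cut of $T$. It is *true* if $P(i,m]$ occurs at $c$. Grammar-based indexes check candidates through fingerprints of arbitrary text substrings [GGK+14], which we cannot compute quickly in $O(b)$ words. This section gives a substitute. Let $\lambda$ be the least power of two with $\lambda\ge\log n$. We may assume $\lambda\ge16K$.

**Theorem 4.1.** *Suppose that $P$ occurs in $T$. Using $O(b)$ words, plus $O(1)$ words for each cut $c$ of interest, we can decide which of $N\le m+1$ given candidates are true in time $O(m+N\lambda^{10})$.*

### 4.1 Basic Idea

We extend the verified part of every candidate in stages, from length $\ell$ to length $\lambda\ell$. Consider candidates that are known to agree with $P$ up to the same cut $t$ of $P$. If we knew the lexicographic order of their continuations, two binary searches would identify those that keep agreeing.

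Anchors provide a small set of common cuts $t$. Storing a lexicographic rank for every stage would be too expensive, so we store it relative to the prefix already verified. Its cost is then the logarithm of the factor by which the number of occurrences drops, and these costs telescope. The code is in the style of Gilbert and Moore [GM59]. Grouping by rounded logarithms of counts is also used in grammar balancing [GJL21].

### 4.2 Encoding

Let $f(X)$ be the number of $p\in[0,n)$ with $T(p,p+|X|]=X$ in the periodic extension of $T$. Extending $X$ on either side cannot increase $f(X)$.

Fix a cut $c$, and let $R$ be the periodic extension of $T$ read from $c$ onward. The *label* of $c$ has one record for each $\ell=\lambda^j$ with $j\ge10$ and $c+\ell\le n$. Put $\tau=\ell/\lambda$ and $g=K\tau\le\ell/16$. The record has a type, and for the first three types we define a *checkpoint* $a$.

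- **Type 1:** $R(0,\ell]$ has a $\tau$-anchor. Then $a$ is the first one.

Otherwise, by Lemma 3.5(c), $R(g,\ell-g]$ has smallest period $q<\tau$. Let $R(s,e]$ be its maximal extension with period $q$ inside $R(0,\lambda\ell]$.

- **Type 2:** $s>0$. Then $a=s+\ell/2$.
- **Type 3:** $s=0$ and $e<\lambda\ell$. Then $a$ is the last root cut of $R(0,e]$.
- **Type 4:** $s=0$ and $e=\lambda\ell$.

A checkpoint always satisfies $\ell/\lambda\le a<\lambda\ell$. Define
$$X=R(0,a],\quad Y=R(a,a+\lambda\ell],\quad \kappa=\lfloor\log f(X)\rfloor,\quad\kappa'=\lfloor\log f(XY)\rfloor.$$
Let $X^\circ$ be the shortest suffix of $X$ with $\lfloor\log f(X^\circ)\rfloor=\kappa$. Sort the $f(X^\circ)<2^{\kappa+1}$ occurrences of $X^\circ$ by the $\lambda\ell$ symbols that follow them, and number them from $0$. Those followed by $Y$ receive $f(X^\circ Y)\ge f(XY)\ge2^{\kappa'}$ consecutive numbers. One of these numbers is a multiple of $2^{\kappa'}$, and we call it the *key* $u$.

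Every record stores its type. Types 1 to 3 also store $\kappa$, $\kappa'$ and the $\kappa+1-\kappa'$ bits of $u/2^{\kappa'}$. Type 3 also stores $\lfloor a/q\rfloor$ as a $\gamma$-code. The checkpoint itself is not stored.

**Lemma 4.2.** *A label takes $O(\log n)$ bits.*

*Proof.* There are $O(\log n/\log\log n)$ records. The types and the values $\kappa,\kappa'$ take $O(\log\log n)$ bits per record.

For the keys, let $\kappa_j=\lfloor\log f(R(0,\lambda^j])\rfloor$. This sequence is nonincreasing and lies in $[0,\log n]$. The record for $\ell=\lambda^j$ has $|X|\ge\lambda^{j-1}$ and $|XY|\le\lambda^{j+2}$, so $\kappa-\kappa'\le\kappa_{j-1}-\kappa_{j+2}$. These differences add up to at most $3\log n$.

A record of type 3 uses $O(\log(e/q))$ further bits. Here $q\le e/2$ is the smallest period of $R(0,e]$, and no longer prefix of $R$ has period $q$. Since $\ell/2\le e<\lambda\ell$, each value of $e$ appears in at most two records.

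Let $(q,e)$ and $(q',e')$ come from such records, with $e<e'$. If $e\ge q+q'$, the periodicity lemma shows that $q$ divides $q'$. Then $R(0,e']$ has period $q$, a contradiction. Thus $e<q+q'$, and so $e<2q'$. Hence $\log(e/q)<1+\log(q'/q)$, and the sum over increasing values of $e$ telescopes to $O(\log n)$. ∎

### 4.3 Verification Algorithm

*Proof of Theorem 4.1.* We store the labels and the structure of Lemma 3.7 with parameter $\lambda^5$. Given $P$, compute its anchors and reject the candidates with $c+m-i>n$. Check the first $\min\{\lambda^{10},m-i\}$ symbols of each other candidate directly. This takes time $O(m+N\lambda^{10})$.

Then run a stage for each $\ell=\lambda^{10},\lambda^{11},\dots$ below $m$. At its start, every undecided candidate satisfies
$$m-i>\ell\quad\text{and}\quad R(0,\ell]=P(i,i+\ell].$$
The stage either finds that the candidate is false, or certifies its first $\min\{\lambda\ell,m-i\}$ symbols. A candidate certified to the end is accepted. Let $\tau=\ell/\lambda$.

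*Step 1: runs.* For every multiple $y$ of $\ell/4$ with $y+2\tau\le m$, test whether $P(y,y+2\tau]$ has a period below $\tau$, and if so compute its run. The time is $O((m/\ell)(\tau+\log m))=O(m/\lambda)$.

For a candidate of type 2, 3 or 4, the periodic part $P(i+g,i+\ell-g]$ contains one of these fragments. We thus know its period $q$, its run $P(s',e']$, and the root cuts of that run.

*Step 2: checkpoints.* For each candidate we either finish the stage or compute $t=i+a$.

- *Type 1.* The cut $t$ is the first $\tau$-anchor of $P$ that is at least $i+10\tau$.
- *Type 2.* The period breaks on the left inside the verified prefix. Hence $s'=i+s$ and $t=s'+\ell/2$.
- *Type 4.* The required symbols agree exactly when $e'\ge\min\{m,i+\lambda\ell\}$.
- *Type 3.* The root cuts give $a\bmod q$ and the record gives $\lfloor a/q\rfloor$, so we know $t$. The periodic prefix of $R$ ends opposite the cut $i+e\in[t,t+q)$.
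  - If $e'<t$, the candidate is true exactly when $e'=m$.
  - If $e'\ge t+q$, it is false, because $R$ leaves the period while $P$ keeps it.
  - Otherwise $t$ is the last root cut of $P(s',e']$, and $R(0,a]=P(i,t]$.

Every remaining candidate has $X=P(i,t]$. Its cut $t$ is an anchor of $P$, or one of two cuts determined by a run from Step 1. So there are $O(m/\tau)$ distinct values of $t$.

*Step 3: binary search.* Group the remaining candidates by $(t,\kappa)$, and sort each group by key. In a group, every $X$ is a suffix of $P(0,t]$ with $\lfloor\log f(X)\rfloor=\kappa$. All members therefore have the same $X^\circ$, namely the shortest such suffix of $P(0,t]$. Their keys refer to the same sorted list, so their strings $Y$ are now in lexicographic order.

Let $W=P(t,\min\{m,t+\lambda\ell\}]$. The members whose $Y$ starts with $W$ are contiguous, and two binary searches find them. A probe compares $R(0,a+|W|]$ with $P(i,t+|W|]$ by Lemma 3.7. The first $a$ symbols agree, so this compares a prefix of $Y$ with $W$. The members found agree with $P$ on $a+|W|\ge\min\{\lambda\ell,m-i\}$ symbols. The others are false.

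*Time.* There are $O(\lambda m/\tau)=O(m\lambda^2/\ell)$ groups, with $O(\lambda)$ probes each. A probe compares at most $2\lambda\ell$ symbols, in time $O(\ell/\lambda^4+K\lambda^5)$. Since $\ell\ge\lambda^{10}$, this is $O(\ell/\lambda^4)$, and all the probes of a stage take time $O(m/\lambda)$. Decoding labels, finding checkpoints and sorting take time $O(N\lambda)$. There are fewer than $\lambda$ stages, so together they take time $O(m+N\lambda^2)$. ∎

## 5 A Self-Index on Macro Schemes

Until Section 5.4 we assume that $P$ occurs in $T$.

### 5.1 Basic Definitions

We separate primary from secondary occurrences as in [KU96], but we define them through the tour.

**Definition 5.1.** A cut $y$ is *critical* if $y=0$, or if $\phi(e)$ is at position $y$ for some irregular event $e$. An occurrence at $p$ is *primary* if $(p,p+m]$ contains a critical cut, and *secondary* otherwise.

There are $O(b)$ critical cuts, and $n$ is one of them.

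Number the events in text order, with $p^\downarrow$ as $p$ and $p^\uparrow$ as $n+p$. By Lemma 3.2, $\phi$ is then a translation on each of $O(b)$ intervals. We split these intervals at the critical cuts and build a move structure for $\phi$. Each of its intervals stores the nearest critical cut on each side.

A *handle* of an occurrence is one of its positions, together with the interval indices of the two events at that position. From a handle we can tell in constant time whether the occurrence is primary.

### 5.2 Primary Occurrences

We produce a list of distinct occurrences, with handles, that includes all the primary ones.

**Grids.** Let $C$ be a set of $O(b)$ cuts, each with a value $\operatorname{reach}(c)\in[0,c]$. Sort the strings $T(c,n]$, and separately the reverses of the strings $T(c-\operatorname{reach}(c),c]$. Index both lists for weak prefix search. Each $c$ gives a grid point whose coordinates are its two ranks. For each $c$ we also store the $O(1)$ words needed by Sections 3 and 4 in both directions, and the interval indices for positions $c$ and $c+1$.

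A *hit* for a split $x\in[0,m]$ is a cut $c\in C$ such that $x\le\operatorname{reach}(c)$ and $P$ occurs at $c-x$. To find the hits, we search the two lists for $P(x,m]$ and for the reverse of $P(0,x]$. We then *verify* that the first string of each returned range starts with its query. If either test fails, there is no hit. Otherwise both ranges are correct, and the hits are the points in their product. Each hit comes with a handle.

It remains to choose $C$ and a small set of splits. As in [CEK+21], we use local consistency for this, but only at a constant number of scales. Let $\theta=\Theta(\log^{\epsilon/5}n)$ be a power of two, where we may assume $\theta\ge16K$. Let $h^*=O(1)$ be the least integer with $\theta^{h^*}\ge\lambda^{10}$.

**Short patterns.** If $m<\theta^2$, let $C$ be the set of positive critical cuts. The reach of $c$ is its distance to the previous critical cut. We try the splits $1,\dots,m$. Each primary occurrence is found once, at its first critical cut.

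If $m\ge\theta^2$, take the largest $h\in[1,h^*]$ with $\theta^{h+1}\le m$. Put $\tau=\theta^h$ and $g=K\tau$, so that $m\ge16g$. We keep two grids for each $h$, one for each of the next two cases.

**Patterns with a $\tau$-anchor.** Let $B$ be the set of values $x-10\tau$, where $x$ ranges over the $\tau$-anchors of $T$. For every critical cut $y$, put into $C$ the predecessor and successor in $B$ of both $y$ and $y-20\tau$, allowing equality. Set $\operatorname{reach}(c)=c-c^--1$, where $c^-$ is the previous element of $C$, or $-1$ if there is none. The splits are the values $x-10\tau$ for the $\tau$-anchors $x$ of $P$. There are at most $m/\tau$ of them.

Consider an occurrence at $p$, and let $I=[p,p+m-20\tau]$. By Lemma 3.5(a), $B\cap I$ is the set of splits shifted by $p$, and so it is nonempty. If the occurrence is primary with critical cut $y$, then $y$ or $y-20\tau$ lies in $I$, because $m\ge40\tau$. The predecessor or the successor of that point in $B$ also lies in $I$, so $C$ meets $I$.

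The condition $c-p\le\operatorname{reach}(c)$ says that $c$ is the first element of $C$ at or after $p$. Hence every primary occurrence is found exactly once, and every other occurrence at most once.

**Patterns with no $\tau$-anchor.** By Lemma 3.5(c), $P(g,m-g]$ has smallest period $q<\tau$. Let $P(s,e]$ be its run.

For every critical cut $y$, consider $T(y+g,y+g+2\tau]$ and $T(y-g-2\tau,y-g]$. Whenever one of these lies in $T$ and has a period below $\tau$, *mark* its run. Let $C$ contain the two ends and the first two root cuts of every marked run, with $\operatorname{reach}(c)=c$.

For a primary occurrence at $p$ with critical cut $y$, one of the two fragments lies inside $T(p+g,p+m-g]$. So the run of $T$ that extends $T(p+s,p+e]$ is marked. A single split now suffices.

- If $s>0$, that run starts at $p+s$, and we use the split $s$.
- If $s=0$ and $e<m$, it ends at $p+e$, and we use the split $e$.
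- Otherwise $P$ has period $q$, and we use its first root cut $x<q$.

In the first two cases every primary occurrence is a hit. In the third, the occurrences of $P$ in a run form a progression with difference $q$. The first one starts fewer than $q$ symbols into the run, so its split falls on one of the first two root cuts.

For this third case, each $c\in C$ stores the run of $T(c,c+2\tau]$ when that fragment has a period below $\tau$. We keep the hits that give the first occurrence in their run, and list each progression to the end of the run.

To shift a handle by $q<\tau$, we divide the intervals of the move structure for $\phi$ into groups of $\tau$ consecutive ones. The new interval lies in the same group or the next. Since $\tau=\log^{O(1)}n$, a predecessor search finds it in constant time.

### 5.3 Secondary Occurrences

A *window* is a sequence of $m$ events of the same kind at consecutive positions $p+1,\dots,p+m$. It *spells* $T(p,p+m]$, and it is *plain* if $(p,p+m]$ contains no critical cut. Each occurrence has two windows, which are plain exactly when it is secondary.

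**Lemma 5.2.** *If $E$ is a plain window, then $\phi^{-1}(E)$, taken event by event, is a window that spells the same string.*

*Proof.* Let $E=(e_1,\dots,e_m)$ and $d_k=\phi^{-1}(e_k)$. Every $d_k$ is regular, since $E$ is plain. So $d_k$ is not at position $n$, and it lies in the same tree as $e_k$ and has the same symbol. For $k<m$ we have $\phi(d_k^+)=e_k^+=e_{k+1}$, and hence $d_{k+1}=d_k^+$. ∎

Applying $\phi^{-1}$ repeatedly to a plain window leads to a window that is not plain, because $\phi$ is a single cycle and some event is irregular. In particular, $P$ has a primary occurrence.

From the list of Section 5.2 we keep and report the primary occurrences. For each of their windows, the handle gives one event, say the $k$-th. We repeat the following step.

1. Apply $\phi$ to the event.
2. Use the nearest critical cuts to test whether the new event is the $k$-th event of a plain window. If not, stop.
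3. If the event is of kind $\downarrow$, report the occurrence of that window.

By Lemma 5.2, each window that passes the test has the previous window as its preimage, so it spells $P$. Conversely, each plain window that spells $P$ is reached exactly once, from the first of its iterated preimages that is not plain. Thus every secondary occurrence is reported once, and the total time is $O(occ)$.

### 5.4 Query Time

*Proof of Theorem 1.1.* There are $O(1)$ grids and $O(1)$ instances of Lemma 3.7, so the space is $O(b)$ words. Extraction is Lemma 3.8. We use the range search structure of [CLP11] with exponent $\epsilon/5$, which takes time $O(\theta)$ per query and per point.

We first bound the *search phase*, which computes the splits, finds and verifies their ranges, and tests the rectangles for emptiness. For short patterns we verify symbol by symbol, and the time is $O(m(m+\theta))=O(\theta^4)$.

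For other patterns there are $N\le m/\tau$ splits, computed in time $O(m)$. Since $\log m+\theta=O(\tau)$, the prefix searches and emptiness tests take time $O(m)$. Verification consists of length checks and of $N$ candidates in each direction.

- If $h=h^*$, then $N\le m/\lambda^{10}$, and Theorem 4.1 takes time $O(m)$.
- If $h<h^*$, then $m<\theta^2\tau$ and $N\le\theta^2$. Lemma 3.7 with parameter $\tau/\theta$ checks one candidate in time $O(\theta^3+\tau)$. The total is $O(\theta^5+m)$.

So the search phase takes time $O(m+\theta^5)=O(m+\log^\epsilon n)$. There are at most $occ$ hits, and everything else takes constant time per occurrence.

We now drop the assumption that $P$ occurs in $T$. Patterns longer than $T$ are rejected at once. For the others, run the search phase under the time limit just proved. If it exceeds the limit, performs an invalid operation, or finds no nonempty verified rectangle, then $P$ does not occur.

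Otherwise, take one such rectangle and repeat its two verifications symbol by symbol, in time $O(m)$. If either fails, then $P$ does not occur, since the search phase is correct on patterns that do. If both succeed, the two ranges are correct, so the rectangle contains a hit. Then $P$ occurs and the whole search phase was correct. This proves part 1.

For part 2, use the structure of [ABR00], which takes constant time per point. Patterns with $m\ge\theta^5$ are then located in time $O(m+occ)$. There are only $O(b\theta^{10})$ fragments $T(p,p+m]$ with $m<\theta^5$ such that $(p,p+m]$ contains a critical cut. Store them in a trie with perfect hashing, and list them with handles at the nodes where they end. This takes $O(b\theta^{15})=O(b\log^{3\epsilon}n)$ words and gives the primary occurrences of shorter patterns directly. Section 5.3 gives the rest. Replacing $\epsilon$ by $\epsilon/3$ completes the proof. ∎

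### 5.5 Construction

Every component can be computed from its definition in time polynomial in $n$. Randomness is needed only to choose the fingerprint and hash functions, and these can be checked and drawn again if they fail. The index is therefore built in expected polynomial time, and its queries are deterministic.

### 5.6 The Cost per Occurrence

The only reason for the factor $\log^\epsilon n$ per occurrence is range reporting. This dependence is unavoidable. The encoding of points in the next proof follows [CHSV08].

**Lemma 5.3.** *Suppose that every text has an index of $O(z)$ words with locating time $(m\log n)^{O(1)}+O(occ\cdot t(n))$, where $t\ge1$. Then $N$ points on an $N\times N$ grid can be stored in $O(N)$ words so that the $k$ points in a rectangle are reported in time $\log^{O(1)}N+O(k\cdot t(n))$, for some $n=\Theta(N\log N)$.*

*Proof.* Write coordinates with $d=\lceil\log N\rceil$ bits. The text starts with all binary strings of lengths $1,\dots,d$, in order of length. It continues with a record $x^{rev}\#y$ for each point $(x,y)$. Each binary string is a single symbol or an earlier string plus one symbol, and each record is two copies and a literal. Greedy parsing minimizes the number of phrases, so $z=O(N)$.

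A rectangle is a disjoint union of $O(d^2)$ products of dyadic intervals. Each product consists of the points whose coordinates start with given bit strings $U$ and $V$. These points correspond one-to-one to the occurrences of $U^{rev}\#V$. Records have equal length, so a table converts each occurrence to its point in constant time. ∎

To our knowledge, no linear-space range reporting structure achieves $\log^{o(1)}N$ time per point, even with polylogarithmic overhead per query.

## 6 Conclusions

We have shown that a text can be searched in time $O(m+(occ+1)\log^\epsilon n)$ within space proportional to its LZ77 parsing, or to any macro scheme. This answers the question of [Kre10] on the quadratic term, and removes the dependence on $H$ and $D$. For an LZ-End parsing with $z_e$ phrases, adding the structure of [BG26] gives a self-index of $O(z_e)$ words with this search time and extraction time $O(\ell+\log^2 n)$.

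The ideal self-index would use $O(z)$ words, locate in time $O(m+occ)$, and extract in time $O(\ell+\log^{O(1)}n)$. We fall short of it in two ways. Our optimal locating time needs an extra space factor of $\log^\epsilon n$, and by Lemma 5.3 removing it requires progress on range reporting. Our extraction from an arbitrary position has an additive cost of $\min\{H\log\log n,n^\epsilon\}$, and polylogarithmic random access in $O(z)$ words remains open.

It would also be useful to count occurrences without listing them, and to build the index in compressed space. We have not implemented the index. The structure of Theorem 3.3 is a single move structure, and is the natural part to test first.
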